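\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
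\newcommand{\fp}{\mathfrak p}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bo}{\mathbf 1}

\title{Chen's Theorem for Pairs of Binary Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ and $G$ be non-proportional irreducible integral binary quadratic forms whose product has no fixed prime divisor. Schinzel's Hypothesis H predicts that they are simultaneously prime infinitely often. We prove that there are $\gg T^2/(\log T)^2$ integer vectors of size $T$ at which $F$ is prime and $G$ has at most two prime factors. In particular, $FG$ has at most three prime factors on a Zariski dense set, improving Marasingha's five. The main step is a Bombieri--Vinogradov theorem, with exponent $1/2-\varepsilon$, for the prime values of $F$ in sublattices of $\Z^2$. It rests on a projective form of Young's large sieve for rationals. As a second application, any admissible family of $54$ forms contains two which are simultaneously prime on a Zariski dense set.
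\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the simultaneous prime values of two binary quadratic forms, see Conjecture \ref{conj:H}. We establish the analogue of Chen's theorem for every such pair, by showing that the prime values of one form have exponent of distribution $1/2-\varepsilon$ with respect to the other, see \S\ref{sec:results}.

\subsection{Simultaneous Prime Values of Binary Forms}

Throughout, a {\bf form} is a binary quadratic form with coprime integer coefficients which is irreducible over $\Q$. It may be definite or indefinite, and we ignore signs when counting prime factors. A finite family of forms is {\bf admissible} if no two are proportional and no prime divides all the values of their product.

The following is a homogeneous version of Hypothesis H \cite{SS58}.

\begin{conj}\label{conj:H}
If $F,G$ is an admissible pair, then the set of $v\in\Z^2$ for which $F(v)$ and $G(v)$ are both prime is Zariski dense.
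\end{conj}

The expected number of such $v$ with $|v|\le T$ has order $T^2/(\log T)^2$.

Much is known about systems of binary forms with at most one nonlinear member. Any number of linear forms can be handled by the work of Green, Tao and Ziegler \cite{GT10,GTZ12}, and a single cubic form by that of Heath-Brown and Moroz \cite{HB01,HBM02}. Fouvry and Iwaniec \cite{FI97} made $x^2+y^2$ and $x$ prime together, and Lam, Schindler and Xiao \cite{LSX20} extended this to other definite forms. Green and Sawhney \cite{GS24} treated $x^2+ny^2$ together with both $x$ and $y$. For a quadratic form together with further linear forms, see the recent paper of Achenjang and Woo \cite{AW26}.

\subsection{The Case of Two Quadratic Forms}

None of these results allows a second nonlinear form. For a pair $F,G$, the best bound we know is due to Marasingha \cite{Mar06}. He applied a two-dimensional sieve to the product, and showed under mild conditions that $F(v)G(v)$ has at most five prime factors infinitely often. This does not force either factor to be prime.

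For twin primes, there are two celebrated approximations to the truth. Chen \cite{Che73} made one member of the pair prime and the other a product of at most two primes. The theorems on bounded gaps (see \cite{May15,Pol14}) make both members prime, for some pair from a finite list.

\begin{question}\label{ques}
Does Chen's theorem hold for every admissible pair of forms? Is there any pair for which Conjecture \ref{conj:H} is true?
\end{question}

\subsection{Statements of the Main Results}\label{sec:results}

We answer both parts of Question \ref{ques} affirmatively.

\begin{thm}\label{thm:chen}
Let $F,G$ be an admissible pair, and let $\Omega\subset\R^2$ be a non-empty bounded open set. Then for all large $T$,
\[
\#\{v\in\Z^2\cap T\Omega:\ F(v)\text{ is prime},\ G(v)\text{ has at most two prime factors}\}\gg\frac{T^2}{(\log T)^2}.
\]
\end{thm}

In the language of Bourgain, Gamburd and Sarnak \cite{BGS10}, the saturation number of $FG$ is therefore at most $3$, while its conjectured value is $2$. The pair $x^2+y^2$, $x^2+2xy-y^2$ gives a concrete instance.

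\begin{cor}
Infinitely many Pythagorean triangles have a prime hypotenuse and legs whose sum has at most two prime factors.
\end{cor}

To sift the values of $G$, one has to count prime values of $F$ in the sublattices on which $G$ vanishes modulo $q$. These have index $q$, and the values of $F$ have size $X=T^2$. The following statement is made precise in Theorem \ref{thm:level}.

\begin{thm}\label{thm:rough}
Fix $\sigma<1/2$. On average over square-free $q\le X^\sigma$ coprime to a fixed integer, the vectors of size $X^{1/2}$ at which $F$ is prime are equidistributed among the points of $\PP^1(\Z/q)$ where $F$ is a unit.
\end{thm}

Inserting this into the Maynard--Tao sieve gives our second application.

\begin{thm}\label{thm:maynard}
Every admissible family of $54$ forms contains a pair for which Conjecture \ref{conj:H} holds. In particular, it holds for $x^2+y^2$ and $(x+hy)^2+y^2$, for some $1\le h\le53$.
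\end{thm}

\begin{rmk}
We do not prove Conjecture \ref{conj:H} for any pair named in advance. The implied constants are ineffective, owing to the use of Siegel's theorem.
\end{rmk}

\begin{rmk}
The sieve weights in \S\ref{sec:chen} are Chen's, with the parameters of \cite[Ch.~10]{Nat96}. Those in \S\ref{sec:maynard} are due to Maynard and Tao, in the form given in \cite{Pol14}. The deepest analytic input is Young's large sieve \cite{You22}. Our contribution is to transfer that inequality to the ring class characters of a quadratic field, and so obtain the distribution estimates which these weights require.
\end{rmk}

\subsection{Organization}

Section \ref{sec:state} contains the precise form of Theorem \ref{thm:rough}, a sketch of its proof, and the results we quote. In \S\ref{sec:setup} we expand the discrepancy in characters. Small conductors and main terms are treated in \S\ref{sec:main}, and large conductors in \S\ref{sec:error}. This proves Theorem \ref{thm:rough}, apart from a large sieve inequality which is derived in \S\ref{sec:LS}. Theorems \ref{thm:chen} and \ref{thm:maynard} are deduced in \S\ref{sec:chen} and \S\ref{sec:maynard}.

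\subsection{Notation}

We write $e(x)=e^{2\pi ix}$, $X=T^2$ and $\cL=\log X$, and $T$ is always large. Implied constants may depend on the forms, on the data $M,v_0,W,C_0$ fixed below, and on $\sigma$, $A$ and $\varepsilon$. The small number $\varepsilon>0$ may change from line to line. The letter $p$ denotes a rational prime, $\fp$ a prime ideal, and $N\fn$ the norm of an ideal. The functions $\mu$, $\Lambda$ and the convolution $*$ are used for ideals as well as integers, and $\tau$ is the divisor function. If $q$ is square-free and $v\not\equiv0\pmod p$ for all $p\mid q$, then $[v]_q$ is the image of $v$ in $\PP^1(\Z/q)$. Products over primes are taken in increasing order.

\section{Level of Distribution and Ingredients}\label{sec:state}

\subsection{Level of Distribution}\label{sec:level}

Let $F=ax^2+bxy+cy^2$ be a form of discriminant $D$. Let $K=\Q(\sqrt D)$, with ring of integers $\cO$ and quadratic character $\chi_F$. Write $D=\ell^2D_K$, where $D_K$ is the discriminant of $K$. For $v=(x,y)\ne0$, put
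\[
\xi(v)=ax+\tfrac12(b+\sqrt D)y,\qquad \fa=\bigl(a,\tfrac12(b+\sqrt D)\bigr),\qquad \ff(v)=\xi(v)\fa^{-1}.
\]
Since $\gcd(a,b,c)=1$, we have $\fa\bar\fa=(a)$. Thus $\ff(v)$ is an integral ideal with
\[
N\ff(v)=|F(v)|,
\]
and $\xi(\Z^2)$ has index $\ell$ in $\fa$.

Fix integral ideals $\fc$ representing the ideal classes of $K$. Let $M$ be any positive multiple of $6aD\prod_\fc N\fc$, and fix $v_0$ with $(F(v_0),M)=1$. Let $\cB\subset\R^2$ be a closed axis-parallel square on which $F$ does not vanish. Let $W:\R^2\to[0,1]$ be a smooth non-zero function supported in $\cB$, and set
\[
w(v)=W(v/T)\,\bo_{\{v\equiv v_0\ (M)\}},\qquad \cX=\frac X{M^2}\int W .
\]
On the support of $w$ we have $|F(v)|\asymp X$, and both conjugates of $\xi(v)$ have size $\asymp T$.

A prime on a summation sign restricts the variable to square-free integers coprime to $M$. For such $q$, the map $\xi$ induces an isomorphism $(\Z/q)^2\cong\cO/q\cO$. We use it to identify
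\[
C_q:=\{P\in\PP^1(\Z/q):F(P)\text{ is a unit}\}\ \cong\ (\cO/q\cO)^\times/(\Z/q)^\times .
\]
This is an abelian group of order
\[
\psi(q)=\psi_F(q)=\prod_{p\mid q}(p-\chi_F(p)).
\]
For a function $h$ on ideals and $P\in C_q$, define the {\bf discrepancy}
\[
\Delta(h;q,P)=\sum_{[v]_q=P}w(v)h(\ff(v))-\frac1{\psi(q)}\sum_{(F(v),q)=1}w(v)h(\ff(v)).
\]

We need two choices of $h$. The first is $\vartheta(\fn)$, which equals $\log N\fn$ if $N\fn$ is a rational prime and vanishes otherwise. For the second, fix $C_0\ge1$, put
\[
z=X^{1/8},\qquad y=(C_0X)^{1/3},
\]
and define
\begin{equation}\label{eq:theta3}
\vartheta_3(\fn)=\sum_{\substack{\fp_1\fp_2\fp_3=\fn\\ z\le N\fp_1<y\le N\fp_2\\ N(\fp_1\fp_2^2)<y^3}}
\frac{\cL}{\log (X/N(\fp_1\fp_2))}\,\log N\fp_3 .
\end{equation}
Here $X^{11/24}\le N(\fp_1\fp_2)<y^2$. So if $N\fn\asymp X$, then $N\fp_3\gg X^{1/3}$ and $\vartheta_3(\fn)\ll\cL$.

\begin{thm}\label{thm:level}
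Let $h=\vartheta$ or $h=\vartheta_3$. For any $0<\sigma<1/2$ and $A\ge1$,
\[
\sideset{}{'}\sum_{q\le X^\sigma}\tau(q)^A\max_{P\in C_q}|\Delta(h;q,P)|\ll X\cL^{-A}.
\]
\end{thm}

\subsection{Sketch of the Argument}

Nothing in this subsection is used later.

The condition $[v]_q=P$ is a congruence modulo the ideal $q\cO$, whose norm is $q^2$. The Bombieri--Vinogradov theorem for $K$ \cite{Hux71} covers moduli of norm below $X^{1/2}$, so it says nothing beyond $q=X^{1/4}$. That is far too little for Chen's method.

However, only about $q$ of the roughly $q^2$ characters modulo $q\cO$ occur in our problem, namely those trivial on $(\Z/q)^\times$. We want a large sieve whose constant reflects the size of this smaller family. Young proved one for the functions $(m,n)\mapsto\chi(m)\bar\chi(n)$, which play the same role for the split algebra $\Q\times\Q$.

The two families are different, but they span nearly the same space. Modulo a prime $p$, each is an orthogonal system of functions of mean zero on $\PP^1(\Z/p)$, and each misses at most two dimensions of the space of such functions. A large sieve inequality depends only on the span, so Young's estimate carries over once the two missing dimensions are accounted for.

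Returning to the basis of characters of $C_q$, we regain multiplicativity in $K$, and the bilinear sums in Vaughan's identity can be estimated by Cauchy--Schwarz. The linear sums are lattice point counts.

\subsection{The Large Sieve on the Projective Line}

We quote Young's inequality in its formulation for rationals ordered by height.

\begin{thm}[Young {\cite[\S1]{You22}}]\label{thm:young}
For $R,H\ge1$ and complex numbers $a_{m,n}$, indexed by coprime positive integers with $mn\le H$,
\[
\sum_{t\le R}\ \sideset{}{^*}\sum_{\chi\ (t)}\Bigl|\sum_{m,n}a_{m,n}\chi(m)\bar\chi(n)\Bigr|^2\ll(RH)^\varepsilon(R^2+H)\sum_{m,n}|a_{m,n}|^2,
\]
where $\chi$ runs over primitive Dirichlet characters.
\end{thm}

Let $r$ be square-free. Call a function on $(\Z/r)^2$ {\bf new} if it is a linear combination of products $\prod_{p\mid r}\phi_p$, where each $\phi_p$ is a function on $(\Z/p)^2$ with
\[
\phi_p(0)=0,\qquad\phi_p(tu)=\phi_p(u)\quad(p\nmid t),\qquad\sum_u\phi_p(u)=0.
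\]
A new function can also be regarded as a function on $\PP^1(\Z/r)$. The next inequality is proved in \S\ref{sec:LS}.

\begin{prop}\label{prop:LS}
Let $R,U\ge1$. For each square-free $r\le R$, let $\Phi_r$ be a set of pairwise orthogonal new functions modulo $r$, all bounded by $1$. If $|a_u|\le1$ for all $u\in\Z^2$, then
\[
\sum_{r\le R}\sum_{\phi\in\Phi_r}\Bigl|\sum_{0<|u|\le U}a_u\phi(u)\Bigr|^2\ll U^2\min\bigl\{R^4+U^2,\ (RU)^\varepsilon(R^2+U^2)\bigr\}.
\]
\end{prop}

\subsection{Prime Elements}

Small moduli are handled by Mitsui's theorem \cite{Mit56}. The version below, for convex sets and uniform in the ideal, is the main theorem of Kai \cite{Kai22}, with the exceptional zero removed by Siegel's bound. We write $\varphi_K(m)=\#(\cO/m\cO)^\times$.

\begin{thm}\label{thm:mitsui}
Let $Y\ge2$, let $\fj$ be a non-zero ideal, and let $1\le m\le(\log Y)^A$. Let $\alpha$ generate the $\cO$-module $\fj/m\fj$. If $\mathcal C\subset K\otimes\R$ is a convex set in the ball of radius $(YN\fj)^{1/2}$ about $0$, then
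\[
\sum_{\substack{\pi\in\mathcal C\cap(\alpha+m\fj)\\ \pi\fj^{-1}\text{ prime}}}\log N(\pi\fj^{-1})
=\frac{\operatorname{vol}(\mathcal C)}{\operatorname{covol}(\fj)\,\varphi_K(m)\,L(1,\chi_F)}+O_{K,A}\bigl(Y(\log Y)^{-A}\bigr).
\]
\end{thm}

\section{Characters and First Reductions}\label{sec:setup}

\subsection{Two Elementary Facts}

If $v,v'$ lie in the support of $w$ and $\ff(v)=\ff(v')$, then $\xi(v)/\xi(v')$ is a unit with bounded conjugates. So each ideal arises from $O(1)$ such vectors. Since there are $O(t)$ ideals of norm at most $t$, it follows that
\begin{equation}\label{eq:triv}
\#\{v:w(v)\ne0,\ \fd\mid\ff(v)\}\ll X/N\fd .
\end{equation}
For the same reason,
\begin{equation}\label{eq:powers}
\sum_v w(v)\,|\Lambda(\ff(v))-\vartheta(\ff(v))|\ll X^{1/2}\cL^2 .
\end{equation}

Next, any smooth $W_1$ supported in $\cB$ satisfies
\begin{equation}\label{eq:rect}
W_1(t)=\int_\cB\partial_1\partial_2W_1(t')\,\bo_{\{t\in\cB,\ t_1>t_1',\ t_2>t_2'\}}\,dt'.
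\end{equation}
Hence counting estimates which hold uniformly for rectangles also hold with smooth weights.

\subsection{Expansion in Characters}

We have $C_r=\prod_{p\mid r}C_p$. Call a character $\lambda$ of $C_r$ {\bf primitive} if it is non-trivial on every factor, and indicate sums over such characters by a star. We regard $\lambda$ as a completely multiplicative function on the elements of $K$ which are integral at the primes dividing $r$, equal to zero on non-units modulo $r$. Put
\[
S_s(h,\lambda)=\sum_{(F(v),s)=1}w(v)h(\ff(v))\lambda(\xi(v)).
\]
By orthogonality on $C_q$,
\begin{equation}\label{eq:expand}
\Delta(h;q,P)=\frac1{\psi(q)}\sum_{\substack{rs=q\\ r>1}}\ \sideset{}{^*}\sum_{\lambda\ (r)}\bar\lambda(P)S_s(h,\lambda).
\end{equation}
Let $R_0=\cL^B$, where $B$ is large in terms of $A$. Split \eqref{eq:expand} as
\[
\Delta=\Delta^\sharp+\Delta^\flat,
\]
where $\Delta^\sharp$ contains the terms with $r\le R_0$. Let $E(h)$ be the sum in Theorem \ref{thm:level}, and define $E^\sharp(h)$ and $E^\flat(h)$ in the same way from $\Delta^\sharp$ and $\Delta^\flat$.

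Inverting \eqref{eq:expand} gives $|S_s(h,\lambda)|\le\psi(q)\max_P|\Delta(h;q,P)|$. Since $\Delta^\sharp$ involves at most $R_0^3$ characters,
\begin{equation}\label{eq:flat}
E^\flat(h)\le(1+R_0^3)E(h).
\end{equation}
We shall also use the bounds
\begin{equation}\label{eq:psi}
\frac{\tau(r)^A}{\psi(r)}\ll r^{-1+\varepsilon},\qquad \sideset{}{'}\sum_{s\le X}\frac{\tau(s)^A}{\psi(s)}\ll\cL^{2^A}.
\end{equation}

\section{Main Terms and Small Conductors}\label{sec:main}

Define
\begin{equation}\label{eq:kappa}
\kappa_F=\prod_{p\mid M}\Bigl(1-\frac1p\Bigr)^{-1}\prod_{p\nmid M}\Bigl(1-\frac{\chi_F(p)}p\Bigr),
\qquad
c_3=\int_{1/8}^{1/3}\frac{\log(2-3\beta)}{\beta(1-\beta)}\,d\beta .
\end{equation}

\begin{prop}\label{prop:main}
We have
\begin{equation}\label{eq:totals}
\sum_vw(v)\vartheta(\ff(v))\sim\kappa_F\cX,\qquad\sum_vw(v)\vartheta_3(\ff(v))\sim c_3\kappa_F\cX .
\end{equation}
Moreover, $E^\sharp(\Lambda)$ and $E^\sharp(\vartheta_3)$ are $O(X\cL^{-A})$.
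\end{prop}

\begin{proof}
Let $r\le R_0$ be square-free and coprime to $M$, and let $(F(u),r)=1$. Let $\fb$ be an ideal coprime to $Mr$ with $N\fb\le X^{3/4}$. We claim that for every fixed $A'$,
\begin{equation}\label{eq:SW}
\sum_{\substack{v\equiv u\ (r)\\ \ff(v)=\fb\fp\text{ for some }\fp}}w(v)\log N\fp=\frac{\kappa_F\cX}{\varphi_K(r)N\fb}+O\Bigl(\frac{X}{N\fb}\cL^{-A'}\Bigr).
\end{equation}

Consider the $v$ with $v\equiv v_0\ (M)$, $v\equiv u\ (r)$ and $\fb\mid\ff(v)$. They have density $(M^2r^2N\fb)^{-1}$ in $\Z^2$. Put $\fj=\fa\fb$ and $m=M^2r$. Since $M\fa\subset\xi(\Z^2)$, their image under $\xi$ is a union of $O(1)$ classes of $\fj/m\fj$. Each of these classes is a generator, because $(F(v),Mr)=1$. By Theorem \ref{thm:mitsui} with $Y\asymp X/N\fb$, the weighted density of prime elements in such a class is
\[
\frac{m^2}{\varphi_K(m)L(1,\chi_F)}=\frac{\kappa_F\,r^2}{\varphi_K(r)}.
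\]
Applying that theorem to rectangles and using \eqref{eq:rect} gives \eqref{eq:SW}.

The first part of \eqref{eq:totals} follows from \eqref{eq:powers} and the case $r=1$, $\fb=\cO$. For the second, take $\fb=\fp_1\fp_2$ and sum using the prime ideal theorem. The resulting constant is
\[
\int_{1/8}^{1/3}\int_{1/3}^{(1-\beta_1)/2}\frac{d\beta_2\,d\beta_1}{\beta_1\beta_2(1-\beta_1-\beta_2)}=c_3 .
\]

Now let $1<r\le R_0$ and $s\le X^\sigma$. We may drop the condition $(F(v),s)=1$ from $S_s(h,\lambda)$ at a cost of $O(X^{7/8}\cL^2)$. For $h=\Lambda$ this follows from \eqref{eq:powers}. For $h=\vartheta_3$ it follows from \eqref{eq:triv}, since $s$ has $O(\cL)$ prime ideal factors and only those of norm at least $z$ matter.

Split $v$ into classes $u$ modulo $r$ and apply \eqref{eq:SW}. The main terms cancel, because $\sum_u\lambda(\xi(u))=0$. Hence $S_s(h,\lambda)\ll X\cL^{-A'}$ for every fixed $A'$. The bound on $E^\sharp$ now follows from \eqref{eq:expand} and \eqref{eq:psi}.
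\end{proof}

\section{Proof of Theorem \ref{thm:level}}\label{sec:error}

\subsection{Bounding the Linear Sums}

\begin{prop}\label{prop:I}
Let $j\in\{0,1\}$ and $h(\fn)=(\log N\fn)^j\sum_{\fd\mid\fn}\alpha(\fd)$, where $\alpha\ll\cL$ is supported on $N\fd\le X^{2/5}$. Then
\[
E^\flat(h)\ll X^\varepsilon\bigl(X^{1/2+\sigma}+X^{19/20}\bigr).
\]
\end{prop}

\begin{proof}
By \eqref{eq:flat}, it suffices to bound $E(h)$. Fix $q$. Only ideals $\fd$ coprime to $Mq$ contribute to $\Delta(h;q,P)$. For these,
\[
\Gamma_\fd=\{v\in\Z^2:\xi(v)\in\fa\fd\}
\]
is a lattice of index $N\fd$. For $P\in\PP^1(\Z/q)$, let $L_P$ be the lattice of index $q$ formed by the vectors lying on the line $P$ modulo $q$. Then
\[
\bo_{\{[v]_q=P\}}=\sum_{k\mid q}\mu(k)\bo_{\{v\in L_P\cap k\Z^2\}}.
\]
The vectors of $L_P\cap k\Z^2\cap\Gamma_\fd$ congruent to $v_0$ modulo $M$ form a coset of a lattice of index $M^2qkN\fd$.

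Recall that a convex set of diameter $O(T)$ contains $\text{area}/\text{covolume}+O(1+T/\delta)$ points of a lattice coset, where $\delta$ is the length of a shortest non-zero vector of the lattice. Let $v_\fd$ be a shortest non-zero vector of $L_P\cap\Gamma_\fd$. By \eqref{eq:rect},
\begin{equation}\label{eq:lattice}
\sum_{\substack{[v]_q=P\\ \fd\mid\ff(v)}}w(v)=\frac{\cX}{N\fd}\prod_{p\mid q}\frac{p-1}{p^2}+O\Bigl(\tau(q)\Bigl(1+\frac T{|v_\fd|}\Bigr)\Bigr).
\end{equation}
If $j=1$, we replace $W(t)$ by $W(t)\log(X|F(t)|)$, which multiplies the error by $\cL$. In both cases the main term is independent of $P$, so it cancels in $\Delta$.

Minkowski's theorem gives $|v_\fd|\ll q^{1/2}X^{1/5}$. A given non-zero vector $v$ of this size equals $v_\fd$ for only $O(X^\varepsilon)$ ideals $\fd$, since $\fd$ must divide the non-zero ideal $\ff(v)$. The lattice $L_P$ has $O(t+t^2/q)$ non-zero vectors of length at most $t$. Summing dyadically,
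\[
\sum_\fd\frac1{|v_\fd|}\ll X^\varepsilon\bigl(1+X^{1/5}q^{-1/2}\bigr),
\]
uniformly in $P$. Therefore
\[
\max_P|\Delta(h;q,P)|\ll X^\varepsilon\bigl(X^{1/2}+X^{7/10}q^{-1/2}\bigr).
\]
It remains to sum over $q\le X^\sigma$.
\end{proof}

\subsection{Bounding the Bilinear Sums}

\begin{prop}\label{prop:II}
Let $h=\alpha*\beta$, where $\alpha,\beta\ll\cL$ both vanish on ideals of norm at most $X^{1/5}$. If $B$ is large enough in terms of $A$, then $E^\flat(h)\ll X\cL^{-A}$.
\end{prop}

\begin{proof}
Fix $s$ and $R\ge R_0$, and consider
\[
\Sigma(R,s)=\sideset{}{'}\sum_{R<r\le2R}\ \sideset{}{^*}\sum_{\lambda\ (r)}|S_s(h,\lambda)|.
\]
Write $\ff(v)=\fm\fn$, and absorb the condition $(F(v),s)=1$ into $\alpha(\fm)$ and $\beta(\fn)$. At the cost of a factor $O(\cL)$, restrict $\fm$ to one ideal class and to a range $Y<N\fm\le2Y$, where
\[
X^{1/5}\ll Y\ll X^{4/5}.
\]

We first pass from ideals to elements. Let $\fc$ be the fixed representative for which $\fm\fc$ is principal. For each $\fm$, choose one generator $\xi_1$ of $\fm\fc$ with both conjugates of size $\asymp Y^{1/2}$. Then
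\[
\xi(v)=\xi_1\xi_2,\qquad\xi_1\in\fc,\qquad\xi_2\in\fa\fc^{-1},\qquad\fn=\xi_2\fc\fa^{-1}.
\]
This is a bijection between the pairs $(v,\fm)$ with $\fm\mid\ff(v)$ and the pairs $(\xi_1,\xi_2)$ with
\begin{equation}\label{eq:cong}
\xi_1\xi_2\in\xi(v_0+M\Z^2).
\end{equation}
In view of the support of $W$, we may restrict $\xi_2$ to be non-zero with both conjugates $O((X/Y)^{1/2})$.

Next we separate the variables. Since $M^2\fa\subset\xi(M\Z^2)$, condition \eqref{eq:cong} depends only on $\xi_1$ modulo $M^2\fc$ and $\xi_2$ modulo $M^2\fa\fc^{-1}$. We remove it by splitting into $O(1)$ pairs of classes. Use $\xi$ to regard $W$ as a function on $K\otimes\R$. It is smooth and compactly supported in the abelian Lie group $(K\otimes\R)^\times$. Fourier inversion on this group gives
\[
W(\xi_1\xi_2/T)=\int\widehat W(\omega)\,\bar\omega(T)\,\omega(\xi_1)\omega(\xi_2)\,d\omega,\qquad\int|\widehat W|\ll1,
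\]
where $\omega$ runs over unitary characters. Finally, $\lambda(\xi_1\xi_2)=\lambda(\xi_1)\lambda(\xi_2)$. We conclude that
\begin{equation}\label{eq:bil}
\Sigma(R,s)\ll\cL^3\sup\ \sideset{}{'}\sum_{R<r\le2R}\ \sideset{}{^*}\sum_{\lambda\ (r)}\Bigl|\sum_{\xi_1}a(\xi_1)\lambda(\xi_1)\Bigr|\,\Bigl|\sum_{\xi_2}b(\xi_2)\lambda(\xi_2)\Bigr|.
\end{equation}
The supremum is over $Y$, and over coefficients $a,b$ which are bounded by $1$ and independent of $r$ and $\lambda$.

Fix $\Z$-bases of $\fc$ and $\fa\fc^{-1}$. The coordinates of $\xi_1$ and $\xi_2$ are then $O(Y^{1/2})$ and $O((X/Y)^{1/2})$. Both lattices agree with $\cO$ locally at every prime not dividing $M$. So in either set of coordinates, the primitive characters $\lambda$ of $C_r$ are pairwise orthogonal new functions on $(\Z/r)^2$. We may thus apply Cauchy--Schwarz and Proposition \ref{prop:LS} to \eqref{eq:bil}.

If $R\le X^{1/20}$, then $R^4\ll\min(Y,X/Y)$, and the first bound of that proposition gives
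\[
\Sigma(R,s)\ll X\cL^3.
\]
If $X^{1/20}<R\le X^\sigma$, the second bound gives
\[
\Sigma(R,s)\ll X^{1/2+\varepsilon}\sup_Y\,(R^2+Y)^{1/2}(R^2+X/Y)^{1/2}\ll X^{1/2+\varepsilon}\bigl(R^2+RX^{2/5}+X^{1/2}\bigr).
\]
Insert these into \eqref{eq:expand}, and sum over $s$ and dyadic $R$ using \eqref{eq:psi}. We obtain
\[
E^\flat(h)\ll X\cL^{3+2^A}R_0^{-1/2}+X^\varepsilon\bigl(X^{1/2+\sigma}+X^{9/10}+X^{19/20}\bigr),
\]
which is acceptable for large $B$.
\end{proof}

\subsection{Completion of the Proof}

On ideals of norm $\asymp X$, the function $\vartheta_3$ is a convolution of the kind in Proposition \ref{prop:II}, with $\fm=\fp_1\fp_2$ and $\fn=\fp_3$. Together with Proposition \ref{prop:main}, this proves Theorem \ref{thm:level} for $\vartheta_3$.

For $\vartheta$, let $U=X^{1/5}$, and let subscripts denote restrictions on the norm. On ideals of norm greater than $U$, Vaughan's identity reads
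\[
\Lambda=\mu_{\le U}*\log N\ -\ \mu_{\le U}*\Lambda_{\le U}*1\ +\ \mu_{>U}*(\Lambda_{>U}*1).
\]
Proposition \ref{prop:I} covers the first two terms, once we write $\log N(\fn\fd^{-1})=\log N\fn-\log N\fd$. Proposition \ref{prop:II} covers the third. In each case the coefficients are $O(\cL)$ in the relevant range, since $\Lambda*1=\log N$. Hence $E^\flat(\Lambda)\ll X\cL^{-A}$, and Proposition \ref{prop:main} gives the same bound for $E(\Lambda)$. Lastly, \eqref{eq:powers} gives $E(\Lambda-\vartheta)\ll X^{1/2+\sigma+\varepsilon}$. \qed

\section{Proof of Proposition \ref{prop:LS}}\label{sec:LS}

\subsection{The First Bound}

A new function modulo $r$ is a linear combination of the characters $u\mapsto e(k\cdot u/r)$ with $\gcd(k_1,k_2,r)=1$. Each $\phi\in\Phi_r$ has squared norm at most $r^2$ on $(\Z/r)^2$. So Bessel's inequality gives
\[
\sum_{\phi\in\Phi_r}\Bigl|\sum_ua_u\phi(u)\Bigr|^2\le\sum_{\substack{k\in(\Z/r)^2\\ \gcd(k_1,k_2,r)=1}}\Bigl|\sum_ua_ue(k\cdot u/r)\Bigr|^2.
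\]
As $r\le R$ varies, the points $k/r$ are distinct and $R^{-2}$-separated in $\R^2/\Z^2$. By the two-dimensional large sieve \cite{Hux68}, the sum over $r$ is $O\bigl((U+R^2)^2\sum|a_u|^2\bigr)$, as required.

\subsection{The Second Bound}

Give functions on $\PP^1(\Z/r)$ the norm defined by counting measure. Let $\Pi_r$ be the orthogonal projection onto the new functions. Then $\Pi_r=\bigotimes_{p\mid r}\Pi_p$, where $\Pi_p$ projects onto the functions of sum zero.

\begin{lem}\label{lem:local}
For any function $Z$ on $\PP^1(\Z/p)$,
\[
\frac p{12}\|\Pi_pZ\|^2\le\sum_{\chi\ne\chi_0}\Bigl|\sum_{(m:n)}Z(m:n)\chi(m)\bar\chi(n)\Bigr|^2+p|Z(0:1)|^2+p|Z(1:0)|^2+\frac1p\Bigl|\sum_PZ(P)\Bigr|^2,
\]
where $\chi$ runs over the non-principal characters modulo $p$.
\end{lem}

\begin{proof}
The image of $\Pi_p$ has dimension $p$. It contains the $p-2$ orthonormal functions $(p-1)^{-1/2}\chi(m)\bar\chi(n)$. These account for the first term, since $p/(p-1)\le2$. Their orthogonal complement in the image is spanned by
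\[
\phi_1=\bo_{(0:1)}-\frac1{p+1},\qquad\phi_2=\bo_{(1:0)}-\frac1{p+1}.
\]
The Gram matrix of $\phi_1,\phi_2$ has eigenvalues $1$ and $(p-1)/(p+1)\ge1/3$. So the projection of $Z$ onto their span has squared norm at most
\[
3|\langle Z,\phi_1\rangle|^2+3|\langle Z,\phi_2\rangle|^2\le6|Z(0:1)|^2+6|Z(1:0)|^2+\frac{12}{p^2}\Bigl|\sum_PZ(P)\Bigr|^2.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:proj}
Let $a_u$ be any complex numbers supported on primitive vectors with $|u|\le U$, and put $Z_r(P)=\sum_{[u]_r=P}a_u$. Then
\[
\sum_{r\le R}\mu^2(r)\,r\,\|\Pi_rZ_r\|^2\ll(RU)^\varepsilon(R^2+U^2)\sum_u|a_u|^2.
\]
\end{lem}

\begin{proof}
The four primitive vectors on the axes trivially contribute $O(R^2\sum|a_u|^2)$. Changing the sign of a coordinate commutes with $\Pi_r$. We may therefore assume that $u=(m,n)$ with $m,n\ge1$.

Inequalities between positive semidefinite Hermitian forms are preserved by tensor products. So Lemma \ref{lem:local} gives
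\[
r\|\Pi_rZ_r\|^2\le\tau(r)^4\sum_{td_1d_2k=r}\frac{d_1d_2}k\ \sideset{}{^*}\sum_{\chi\ (t)}\Bigl|\sum_{d_1\mid m,\ d_2\mid n}a_{m,n}\chi(m)\bar\chi(n)\Bigr|^2 .
\]
Fix $d_1,d_2,k$, and write $m=d_1m'$, $n=d_2n'$. The factor $\chi(d_1)\bar\chi(d_2)$ has modulus one and can be removed. By positivity, we then extend the sum to all $t\le R/(d_1d_2)$. We have $(m',n')=1$ and $m'n'\le U^2/(d_1d_2)$, so Theorem \ref{thm:young} bounds this sum by
\[
(RU)^\varepsilon\,\frac{d_1d_2}k\Bigl(\frac{R^2}{(d_1d_2)^2}+\frac{U^2}{d_1d_2}\Bigr)\sum_{d_1\mid m,\ d_2\mid n}|a_{m,n}|^2
\le(RU)^\varepsilon\,\frac{R^2+U^2}k\sum_{d_1\mid m,\ d_2\mid n}|a_{m,n}|^2 .
\]
Summing over $k\le R$ costs a logarithm, and summing over $d_1,d_2$ costs $\tau(m)\tau(n)\ll U^\varepsilon$.
\end{proof}

Each $\phi\in\Phi_r$ has squared norm at most $r\tau(r)$ on $\PP^1(\Z/r)$. By Bessel's inequality and Lemma \ref{lem:proj},
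\begin{equation}\label{eq:prim}
\sum_{r\le R}\sum_{\phi\in\Phi_r}\Bigl|\sum_{\substack{|u|\le U\\ u\text{ primitive}}}a_u\phi(u)\Bigr|^2\ll(RU)^\varepsilon(R^2+U^2)\sum_u|a_u|^2.
\end{equation}
For a general vector, write $u=du'$ with $d\ge1$ and $u'$ primitive. Then $\phi(u)=\phi(u')$ if $(d,r)=1$, and $\phi(u)=0$ otherwise. Apply the triangle inequality in $d$, followed by \eqref{eq:prim} and $|a_u|\le1$. The square root of the sum in Proposition \ref{prop:LS} is
\[
\ll(RU)^\varepsilon(R^2+U^2)^{1/2}\sum_{d\le U}\frac Ud,
\]
which gives the second bound. \qed

\section{Proof of Theorem \ref{thm:chen}}\label{sec:chen}

\subsection{The Two Sifting Sequences}

Let $F,G$ be admissible. Their resultant is non-zero. Choose $M$ divisible by it, and meeting the requirement of \S\ref{sec:level} for both forms. By admissibility, there is a $v_0$ with $(F(v_0)G(v_0),M)=1$. Choose a square $\cB\subset\Omega$ on which $FG\ne0$, and take $C_0$ larger than the maximum of $|F|$ and $|G|$ on $\cB$. Let $\fg(v)$ be the ideal attached to $G$, in its own field. We work with the sequences
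\[
a(v)=w(v)\vartheta(\ff(v)),\qquad b(v)=w(v)\vartheta_3(\fg(v)).
\]
The first is sifted by the prime factors of $G(v)$, and the second by those of $F(v)$. Their local densities are the multiplicative functions given by
\[
g(p)=\frac{1+\chi_G(p)}{p-\chi_F(p)},\qquad\tilde g(p)=\frac{1+\chi_F(p)}{p-\chi_G(p)}\qquad(p\nmid M),
\]
and by $g(p)=\tilde g(p)=0$ for $p\mid M$.

\begin{lem}\label{lem:rem}
For any $\sigma<1/2$ and $A\ge1$,
\[
\sum_{d\le X^\sigma}\mu^2(d)\Bigl|\sum_{d\mid G(v)}a(v)-g(d)\sum_va(v)\Bigr|
+\sum_{d\le X^\sigma}\mu^2(d)\Bigl|\sum_{d\mid F(v)}b(v)-\tilde g(d)\sum_vb(v)\Bigr|\ll X\cL^{-A}.
\]
\end{lem}

\begin{proof}
The terms with $(d,M)>1$ vanish. For $p\nmid M$, the form $G$ has $1+\chi_G(p)$ zeros in $\PP^1(\Z/p)$, and none of them is a zero of $F$. If $a(v)\ne0$, then $v$ is primitive and $(F(v),d)=1$. So the term for $d$ in the first sum is at most $\tau(d)\max_P|\Delta(\vartheta;d,P)|$, and Theorem \ref{thm:level} applies.

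The same argument, with $F$ and $G$ exchanged, bounds the second sum if we insert the condition $(G(v),d)=1$ in both sums over $v$. As in the proof of Proposition \ref{prop:main}, this changes $\sum_vb(v)$ by $O(X^{7/8}\cL^2)$. That is acceptable, since $\sum_d\mu^2(d)\tilde g(d)\ll X^\varepsilon$.

It remains to consider $v$ with $b(v)\ne0$, $d\mid F(v)$ and $(G(v),d)>1$. Some prime $p\nmid M$ then divides both $F(v)$ and $G(v)$, and hence divides $v$. Every prime ideal dividing $\fg(v)$ has norm at least $z$, so $p\ge X^{1/16}$. There are $O(X^{15/16})$ such $v$, and each occurs for $O(X^\varepsilon)$ values of $d$.
\end{proof}

Let $V(t)=\prod_{p<t}(1-g(p))$, and define $\tilde V$ likewise. For $p\nmid M$,
\[
\Bigl(1-\frac{\chi_F(p)}p\Bigr)(1-g(p))=1-\frac{1+\chi_F(p)+\chi_G(p)}p,
\]
which is symmetric in $F$ and $G$. By \eqref{eq:kappa} and Mertens' theorem,
\begin{equation}\label{eq:sym}
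\kappa_FV(t)\sim\kappa_G\tilde V(t)\sim\frac{e^{-\gamma}\fS}{\log t},
\end{equation}
where $\gamma$ is Euler's constant and
\[
\fS=\prod_{p\mid M}\Bigl(1-\frac1p\Bigr)^{-2}\prod_{p\nmid M}\Bigl(1-\frac1p\Bigr)^{-1}\Bigl(1-\frac{1+\chi_F(p)+\chi_G(p)}p\Bigr).
\]
This product converges because $\chi_F$ and $\chi_G$ are non-principal, and it is positive because $6\mid M$. Similarly,
\begin{equation}\label{eq:mertens}
\sum_{p<t}g(p)=\log\log t+\text{const}+O(1/\log t),
\end{equation}
and the same holds for $\tilde g$.

Both sieve problems are therefore linear, and we recall the bounds of \cite[Theorem 1]{Iwa80}. Sift a non-negative sequence with approximate mass $H$ and density $g$ by the primes below $t$, at level $Q=t^s$ with $s\ge1$. The sifted mass lies between the two quantities
\[
HV(t)\bigl(f_\pm(s)+O((\log Q)^{-1/3})\bigr)\pm\sum_d|r_d|,
\]
where $r_d$ are the remainders, and $d<Q$ runs over square-free products of primes below $t$. Here
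\[
f_+(s)=\frac{2e^\gamma}s\quad(1\le s\le3),\qquad f_-(s)=\frac{2e^\gamma\log(s-1)}s\quad(2\le s\le4).
\]

\subsection{Chen's Weights}

Say that $v$ is {\bf rough} if $G(v)$ has no prime factor below $z$. Say that $v$ is {\bf exceptional} if $|G(v)|=p_1p_2p_3$ with $z\le p_1<y\le p_2<p_3$. Put
\[
S_1=\sum_{v\text{ rough}}a(v),\qquad S_2=\sum_{z\le p<y}\ \sum_{\substack{v\text{ rough}\\ p\mid G(v)}}a(v),\qquad S_3=\sum_{v\text{ exceptional}}a(v).
\]
Let $S$ be the sum of $a(v)$ over those $v$ for which $G(v)$ has at most two prime factors. We claim that
\begin{equation}\label{eq:chen}
S\ge S_1-\tfrac12S_2-\tfrac12S_3-O(X^{7/8}\cL).
\end{equation}

Each rough $v$ is counted in $S_1-\frac12S_2-\frac12S_3$ with coefficient at most $1$. If $p^2\mid G(v)$, then $\fg(v)$ is divisible by one of at most three ideals of norm $p^2$. So by \eqref{eq:triv}, only $O(X/z)$ rough vectors in the support of $w$ have $G(v)$ not square-free.

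Suppose then that $v$ is rough, and that $G(v)$ is square-free with at least three prime factors. Since $|G(v)|<y^3$, at most two of them are at least $y$. If two or more lie below $y$, the coefficient of $v$ is at most $0$ on account of $S_2$. If exactly one does, then $v$ is exceptional and its coefficient is $0$. This proves \eqref{eq:chen}.

\subsection{Estimating the Three Sums}

Fix $\sigma$ slightly below $1/2$, and set $\cM=\fS\cX/\cL$. The masses of our sequences are given by \eqref{eq:totals}, and the sieve products by \eqref{eq:sym}. Lemma \ref{lem:rem} shows that all the remainder terms below are $o(\cM)$.

For $S_1$, the lower bound sieve at level $X^\sigma$ has $s=8\sigma$, and gives
\[
S_1\ge\Bigl(\frac2\sigma\log(8\sigma-1)+o(1)\Bigr)\cM .
\]

For $S_2$, apply the upper bound sieve for each $p=X^\beta$, with mass $g(p)\sum_va(v)$ and level $X^\sigma/p$. Then $s=8(\sigma-\beta)$ lies in $[1,3]$. The moduli $pd$ which occur are distinct, square-free, and below $X^\sigma$. Summing over $p$ by \eqref{eq:mertens},
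\[
S_2\le\Bigl(\int_{1/8}^{1/3}\frac{2\,d\beta}{\beta(\sigma-\beta)}+o(1)\Bigr)\cM .
\]

For $S_3$, we switch the roles of the two forms. If $v$ is exceptional and $w(v)\ne0$, then $\fg(v)=\fp_1\fp_2\fp_3$ with $N\fp_i=p_i$. This factorization occurs in \eqref{eq:theta3}, and $p_3\asymp X/(p_1p_2)$. Hence $a(v)\le(1+o(1))b(v)$. If $a(v)\ne0$, then $F(v)$ has no prime factor below $X^{\sigma/2}$. The upper bound sieve for $b$, at level $X^\sigma$ and with $s=2$, gives
\[
S_3\le(1+o(1))\,c_3\kappa_G\cX\,\tilde V(X^{\sigma/2})\,e^\gamma=\Bigl(\frac{2c_3}\sigma+o(1)\Bigr)\cM .
\]

As $\sigma\to1/2$, the three constants tend to $4\log3$, $4\log6$ and $4c_3$. The constant in \eqref{eq:chen} thus tends to
\[
4\log3-2\log6-2c_3=2\bigl(\log\tfrac32-c_3\bigr).
\]
We have $\log(1+t)\le t-t^2/3$ for $0\le t\le5/8$. Indeed, the difference of the two sides vanishes at $0$, increases up to $1/2$, then decreases, and is still positive at $5/8$. Taking $t=1-3\beta$ in \eqref{eq:kappa} gives
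\[
c_3\le\tfrac23\log\tfrac83-\tfrac{10}3\log\tfrac{21}{16}+\tfrac58<0.373,
\]
whereas $\log\frac32>0.405$. So for $\sigma$ close enough to $1/2$ and $T$ large, $S\ge\cM/16$. Since $a(v)\ll\cL$, the number of vectors counted by $S$ is $\gg X/\cL^2$. \qed

\section{Proof of Theorem \ref{thm:maynard}}\label{sec:maynard}

Let $k=54$. For $\Psi\in L^2([0,\infty)^k)$ of compact support, put
\[
I=\int\Psi^2,\qquad J_j=\int\Bigl(\int\Psi\,dt_j\Bigr)^2\prod_{i\ne j}dt_i .
\]
It is shown in \cite{Pol14} that the supremum of $\sum_jJ_j/I$, over real $\Psi$ supported in the unit simplex, exceeds $4.002$. By scaling and approximation, there are $\sigma<1/2$ and a smooth $\Psi$, compactly supported in $\{t_i>0,\ \sum t_i<\sigma/2\}$, for which
\begin{equation}\label{eq:IJ}
\sum_jJ_j>I .
\end{equation}
Choose $f\in C_c^\infty(\R^k)$ which agrees with $\int_{t_1}^\infty\cdots\int_{t_k}^\infty\Psi$ on $[0,\infty)^k$.

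The main terms come from the following variant of \cite[Lemma 4.1]{Pol14}.

\begin{lem}\label{lem:fourier}
Let $K_1,\dots,K_m$ be quadratic fields with characters $\chi_i$. Let $g_i\ge0$ be multiplicative, with $g_i(p)=(1+\chi_i(p))/p+O(p^{-2})$ and $\sum_ig_i(p)<1$. For real $\phi\in C_c^\infty(\R^m)$, put
\[
\eta_d=\phi\Bigl(\frac{\log d_1}{\cL},\dots,\frac{\log d_m}{\cL}\Bigr)\prod_i\mu(d_i).
\]
Summing over $d,d'$ for which the least common multiples $[d_i,d_i']$ are pairwise coprime, we have
\[
\sum_{d,d'}\eta_d\eta_{d'}\prod_ig_i([d_i,d_i'])=\cL^{-m}\Bigl(C\int_{[0,\infty)^m}(\partial_1\cdots\partial_m\phi)^2+o(1)\Bigr),
\]
where $C=\prod_p(1-\sum_ig_i(p))(1-1/p)^{-m}$.
\end{lem}

\begin{proof}
Write $\phi(t)=\int\widehat\phi(x)\prod_ie^{-(1+\mathrm ix_i)t_i}\,dx$, with $\widehat\phi$ rapidly decreasing. Put $s_i=(1+\mathrm ix_i)/\cL$, and define $s_i'$ likewise. The sum equals the integral of $\widehat\phi(x)\widehat\phi(x')$ against
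\[
\prod_p\Bigl(1-\sum_ig_i(p)\bigl(p^{-s_i}+p^{-s_i'}-p^{-s_i-s_i'}\bigr)\Bigr)=H(s,s')\prod_i\frac{\zeta_{K_i}(1+s_i+s_i')}{\zeta_{K_i}(1+s_i)\zeta_{K_i}(1+s_i')}.
\]
Here $H$ is an Euler product converging absolutely near $0$. The left side is always $O(\cL^{O(1)})$, so we may restrict to $|x|,|x'|\le\cL^{1/2}$. In that range, the right side is $(C+o(1))\prod_is_is_i'/(s_i+s_i')$. Extend the integral back to all $x,x'$, and insert
\[
\frac1{2+\mathrm ix_i+\mathrm ix_i'}=\int_0^\infty e^{-(2+\mathrm ix_i+\mathrm ix_i')t_i}\,dt_i .
\]
The integrals over $x$ and $x'$ then each give $(-1)^m\partial_1\cdots\partial_m\phi(t)$.
\end{proof}

Let $F_1,\dots,F_k$ be admissible, with ideals $\ff_i(v)$ and $\rho_i(p)=1+\chi_{F_i}(p)$. Choose $M,v_0,\cB,C_0$ as in \S\ref{sec:chen}, for all pairs at once, with $M$ also divisible by every prime up to a large constant $p_0>4k$. Define $\eta_d$ using $\phi=f$, and set
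\[
\nu(v)=w(v)\Bigl(\sum_d\eta_d\Bigr)^2 .
\]
The sum is over those $d$ such that, for each $i$, we have $d_i\mid F_i(v)$ and no prime factor of $d_i$ divides $v$.

Open the square. The numbers $[d_i,d_i']$ which occur are pairwise coprime and coprime to $M$, and their product $q$ is at most $X^\sigma$. Each $q$ arises $O(\tau(q)^{O(1)})$ times. The condition on $v$ is that $[v]_q$ be one of $\prod_i\prod_{p\mid[d_i,d_i']}\rho_i(p)$ points.

First apply \eqref{eq:lattice} with $\fd=\cO$. The total error is $O(X^{1/2+\sigma+\varepsilon})$. Lemma \ref{lem:fourier}, with $g_i(p)=\rho_i(p)(p-1)/p^2$ for $p\nmid M$ and $g_i(p)=0$ otherwise, gives
\[
\sum_v\nu(v)=(C^{(0)}I+o(1))\,\cX\cL^{-k},
\]
where $C^{(0)}>0$ is the corresponding value of $C$.

Next insert the weight $\vartheta(\ff_j(v))$. This forces $d_j=d_j'=1$, and $F_j$ is a unit at all the points in question. Use Theorem \ref{thm:level} and \eqref{eq:totals} for $F_j$. Then apply Lemma \ref{lem:fourier} in the other $k-1$ variables, with $g_i(p)=\rho_i(p)/(p+1-\rho_j(p))$ for $p\nmid M$. Writing $C^{(j)}$ for the value of $C$, we get
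\[
\sum_v\nu(v)\vartheta(\ff_j(v))=(\kappa_{F_j}C^{(j)}J_j+o(1))\,\cX\cL^{1-k}.
\]
A comparison of Euler factors shows that
\[
\frac{\kappa_{F_j}C^{(j)}}{C^{(0)}}=\prod_{p\nmid M}\Bigl(1-\frac1{p^2-(p-1)\sum_i\rho_i(p)}\Bigr)=1+O(1/p_0).
\]
So if $p_0$ is large enough, \eqref{eq:IJ} gives
\[
\sum_v\nu(v)\Bigl(\sum_j\vartheta(\ff_j(v))-\log(C_0X)\Bigr)\gg X\cL^{1-k}.
\]
A term is positive only if at least two of the $F_j(v)$ are prime, and every term is $O(X^\varepsilon)$. Hence one fixed pair of forms is simultaneously prime at $\gg T^{2-\varepsilon}$ points of $T\cB$, for arbitrarily large $T$. A fixed algebraic curve contains only $O(T)$ such points, so the set is Zariski dense.

For the last assertion of the theorem, take the forms $(x+jy)^2+y^2$ with $0\le j\le53$. They all equal $1$ at $(1,0)$, so the family is admissible. The substitution $x\mapsto x-iy$ carries the pair with indices $i<j$ to the pair with indices $0$ and $h=j-i$. \qed

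\begin{thebibliography}{HBM02}

\bibitem[AW26]{AW26}
N.~Achenjang and K.~Woo.
\newblock Prime values of linear forms and a quadratic form: one proof and two arithmetic applications, 2026.
\newblock {\tt arXiv:2611.16062}.

\bibitem[BGS10]{BGS10}
J.~Bourgain, A.~Gamburd, and P.~Sarnak.
\newblock Affine linear sieve, expanders, and sum-product.
\newblock {\em Invent. Math.}, 179:559--644, 2010.

\bibitem[Che73]{Che73}
J.-R. Chen.
\newblock On the representation of a larger even integer as the sum of a prime and the product of at most two primes.
\newblock {\em Sci. Sinica}, 16:157--176, 1973.

\bibitem[FI97]{FI97}
\'E.~Fouvry and H.~Iwaniec.
\newblock Gaussian primes.
\newblock {\em Acta Arith.}, 79:249--287, 1997.

\bibitem[GS24]{GS24}
B.~Green and M.~Sawhney.
\newblock Primes of the form $p^2+nq^2$, 2024.
\newblock {\tt arXiv:2410.04189}.

\bibitem[GT10]{GT10}
B.~Green and T.~Tao.
\newblock Linear equations in primes.
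\newblock {\em Ann. of Math. (2)}, 171:1753--1850, 2010.

\bibitem[GTZ12]{GTZ12}
B.~Green, T.~Tao, and T.~Ziegler.
\newblock An inverse theorem for the Gowers $U^{s+1}[N]$-norm.
\newblock {\em Ann. of Math. (2)}, 176:1231--1372, 2012.

\bibitem[HB01]{HB01}
D.~R. Heath-Brown.
\newblock Primes represented by $x^3+2y^3$.
\newblock {\em Acta Math.}, 186:1--84, 2001.

\bibitem[HBM02]{HBM02}
D.~R. Heath-Brown and B.~Z. Moroz.
\newblock Primes represented by binary cubic forms.
\newblock {\em Proc. London Math. Soc. (3)}, 84:257--288, 2002.

\bibitem[Hux68]{Hux68}
M.~N. Huxley.
\newblock The large sieve inequality for algebraic number fields.
\newblock {\em Mathematika}, 15:178--187, 1968.

\bibitem[Hux71]{Hux71}
M.~N. Huxley.
\newblock The large sieve inequality for algebraic number fields. III. Zero-density results.
\newblock {\em J. London Math. Soc. (2)}, 3:233--240, 1971.

\bibitem[Iwa80]{Iwa80}
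H.~Iwaniec.
\newblock Rosser's sieve.
\newblock {\em Acta Arith.}, 36:171--202, 1980.

\bibitem[Kai22]{Kai22}
W.~Kai.
\newblock Notes on Mitsui's Prime Number Theorem with Siegel zeros, 2022.
\newblock {\tt arXiv:2209.11816}.

\bibitem[LSX20]{LSX20}
P.~C.-H. Lam, D.~Schindler, and S.~Y. Xiao.
\newblock On prime values of binary quadratic forms with a thin variable.
\newblock {\em J. London Math. Soc. (2)}, 102:749--772, 2020.

\bibitem[Mar06]{Mar06}
G.~Marasingha.
\newblock On the representation of almost primes by pairs of quadratic forms.
\newblock {\em Acta Arith.}, 124:327--355, 2006.

\bibitem[May15]{May15}
J.~Maynard.
\newblock Small gaps between primes.
\newblock {\em Ann. of Math. (2)}, 181:383--413, 2015.

\bibitem[Mit56]{Mit56}
T.~Mitsui.
\newblock Generalized prime number theorem.
\newblock {\em Jpn. J. Math.}, 26:1--42, 1956.

\bibitem[Nat96]{Nat96}
M.~B. Nathanson.
\newblock {\em Additive Number Theory: The Classical Bases}.
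\newblock Graduate Texts in Mathematics 164. Springer, 1996.

\bibitem[Pol14]{Pol14}
D.~H.~J. Polymath.
\newblock Variants of the Selberg sieve, and bounded intervals containing many primes.
\newblock {\em Res. Math. Sci.}, 1:12, 2014. Numbering as in {\tt arXiv:1407.4897}.

\bibitem[SS58]{SS58}
A.~Schinzel and W.~Sierpi\'nski.
\newblock Sur certaines hypoth\`eses concernant les nombres premiers.
\newblock {\em Acta Arith.}, 4:185--208, 1958.

\bibitem[You22]{You22}
M.~P. Young.
\newblock The large sieve for self-dual Eisenstein series of varying levels.
\newblock arXiv, 2022.

\end{thebibliography}

\end{document}
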